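# THE RANDOM FIELD MODEL AT CRITICALITY: FAILURE OF DIMENSIONAL REDUCTION IN $d=4$

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study ferromagnetic continuous spins in a quartic potential, and Ising spins, in a Gaussian random field. We prove that in four dimensions these models cannot have the critical exponents of the pure two-dimensional Ising model, at any temperature and any strength of the disorder. Thus the dimensional reduction predicted by Parisi and Sourlas, which had been disproved in $d=3$, fails in $d=4$ as well. More generally, the ratio of susceptibilities required by supersymmetry is impossible in $d=4$ whenever the spontaneous magnetization vanishes. The main tool is a converse to the inequality of Schwartz and Soffer, valid in every dimension. We obtain it by revealing the fields along a Brownian motion and combining the convexity of the free energy with FKG monotonicity.

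## I. Introduction

There are two basic questions about a ferromagnet in a random field: whether it orders, and how it behaves at the point where the order is lost. Perturbation theory offers one answer to both. Order by order, the random field $\phi^4$ theory in $d$ dimensions has the critical behavior of the pure theory in $d-2$ dimensions [AIM], [Y]. Parisi and Sourlas [PS] traced this *dimensional reduction* to a hidden supersymmetry. Their derivation requires the classical field equation to have a single solution, which is not so for a double well. It has been asked ever since in which dimensions the conclusion survives.

The first question is well understood. As Imry and Ma [IM] predicted, there is no order in $d=2$ [AW], and there is order at weak disorder in $d\ge3$. For Ising spins this was proved by Imbrie [I] at zero temperature and by Bricmont and Kupiainen [BK] at low temperature. Külske [K] proved it for the $\phi^4$ theory with deep wells. Ding and Zhuang [DZ] found a short proof for Ising spins, and Ding, Liu and Xia [DLX] reached all temperatures below the pure critical one. A one-dimensional ferromagnet does not order, so these theorems refute dimensional reduction in $d=3$. They say nothing against it in $d=4$. There both the random model and its two-dimensional counterpart have a transition, and only the exponents are at stake.

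On the second question the evidence has come from physics. Simulations indicate that dimensional reduction fails in $d=4$ [FMPS1] and holds to good accuracy in $d=5$ [FMPS2]. Renormalization group calculations place the threshold near $5.1$ [TT] or between $4$ and $5$ [KRT]. Mathematically, the reduction is known to be true for convex potentials [KLP] and for branched polymers [BI]. The exponent inequalities of Schwartz and Soffer [SS] and of Chayes, Chayes, Fisher and Spencer [CCFS] are compatible with it in $d=4$. So is the heuristic bound $\theta\le d/2$ of Fisher [F] on the exponent $\theta$ defined below. To our knowledge, no proof of its failure was available in any dimension above three.

In the present paper we give such a proof for $d=4$. We do not need to locate the critical point or to construct it. We prove inequalities that hold for all values of the parameters, and the predicted exponents violate them.

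We now define the models. Let $\mathbb T_L=(\mathbb Z/L\mathbb Z)^d$, $L\ge3$, and write $|x-y|$ for the distance in the maximum norm. The Hamiltonian is

$$
\mathcal H^h(\phi)=\frac J2\sum_{\{x,y\}}(\phi_x-\phi_y)^2+\sum_xV(\phi_x)-\sum_xh_x\phi_x ,
\tag{1.1}
$$

where $J\ge0$ and the first sum runs over nearest neighbors. In the *continuous spin model*, $\phi_x\in\mathbb R$ and $V(s)=gs^4-vs^2$ with $g>0$, $v\in\mathbb R$. In the *Ising model*, $\phi_x=\pm1$, $V=0$, and integrals over $\phi$ are sums. All statements below concern both models. The fields $h_x$ are independent centered Gaussians of variance $\sigma^2>0$, except in Proposition 5.2. At temperature $T>0$ we put

$$
F(h)=T\log\int d\phi\;e^{-\mathcal H^h(\phi)/T},\qquad m_x(h)=\frac{\partial F}{\partial h_x}=\langle\phi_x\rangle .
\tag{1.2}
$$

At $T=0$ we put $F=-\min\mathcal H^h$ and let $m(h)$ be the ground state. If there are several, we take the midpoint of the largest and the smallest. In all cases $F$ is convex and $m$ is a subgradient.

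The connected and disconnected correlation functions are

$$
G_L(x-y)=\sigma^{-2}\,\mathbb E[m_xh_y],\qquad \bar G_L(x-y)=\mathbb E[m_xm_y].
\tag{1.3}
$$

By integration by parts, $G_L$ is the mean response to a field. For $T>0$ it equals $T^{-1}\mathbb E\langle\phi_x;\phi_y\rangle$. We write $G,\bar G$ for pointwise limits along any sequence $L\to\infty$. With $M_L=\sum_xm_x$, the two susceptibilities and the size of the magnetization per site are

$$
\chi_L=\sum_xG_L(x),\qquad \bar\chi_L=\sum_x\bar G_L(x)=L^{-d}\,\mathbb EM_L^2,\qquad \mu_L=L^{-d}\|M_L\|_{3/2}.
\tag{1.4}
$$

Here and below $\|\cdot\|_p$ is the $L^p$ norm with respect to the disorder.

We need two more quantities. Adding a uniform field $H$, let $\psi(H)=\lim_LL^{-d}\mathbb EF(h+H)$, and let $\mathfrak m(H)$ be its right derivative. Thus $\mathfrak m(0)$ is the spontaneous magnetization. Next, let $m_x^{\pm,r}$ be the value of $m_x$ after $h_y$ has been replaced by $\pm|y-x|$ at all sites with $|y-x|>r$. The boundary influence is

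$$
b_r=\sup_L\mathbb E\,m_0^{+,r}.
\tag{1.5}
$$

The strong field stands in for the plus boundary condition, since real spins have no largest configuration. For Ising spins, the FKG inequality bounds $b_r$ by the mean magnetization at the center of a box of radius $r$ with plus boundary condition.

At a continuous transition one expects

$$
\begin{gathered}
G(x)\approx|x|^{-(d-2+\eta)},\qquad \bar G(x)\approx|x|^{-(d-4+\bar\eta)},\qquad \mathfrak m(H)\approx H^{1/\delta},\\
\chi_L\approx L^{2-\eta},\qquad\bar\chi_L\approx L^{4-\bar\eta},\qquad \mu_L\approx b_L\approx L^{-\Delta}
\end{gathered}
\tag{1.6}
$$

for $d<6$. Here $\Delta=\frac12(d-4+\bar\eta)$ is the exponent usually written $\beta/\nu$. The ratio $\bar\chi_L/\chi_L$ grows like $L^\theta$ with $\theta=2+\eta-\bar\eta$. Supersymmetry implies $\theta=2$. In $d=4$, dimensional reduction gives the values of the planar Ising model:

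$$
\eta=\bar\eta=\tfrac14,\qquad\Delta=\tfrac18,\qquad\delta=15 .
\tag{1.7}
$$

Our main result rules these values out, both on the torus and in infinite volume.

**Theorem 1:** *Let $d=4$, and let $J,T\ge0$, $\sigma>0$ and $V$ be arbitrary. In each of the following three lines, the bounds cannot hold together:*

*(i) $L^{-4}\,\mathbb E|M_L|\ge L^{-1/8+o(1)}$ and $\chi_L\le L^{7/4+o(1)}$;*

*(ii) $\bar\chi_L\ge L^{15/4+o(1)}$, $\ \chi_L\le L^{7/4+o(1)}$ and $\mathfrak m(H)\le H^{1/15+o(1)}$;*

*(iii) $\bar G(x)\ge|x|^{-1/4+o(1)}$, $\ G(x)\le|x|^{-9/4+o(1)}$ and $b_r\le r^{-1/8+o(1)}$.*

*The terms $o(1)$ refer to $L,|x|,r\to\infty$ and $H\downarrow0$.*

**Remark:** We do not prove that the transition is continuous or that exponents exist, and Theorem 1 needs neither. A version for non-Gaussian fields, including the uniform law and, for Ising spins at $T>0$, the law on $\pm\sigma$, is given in Proposition 5.2.

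Behind Theorem 1 is the following inequality.

**Theorem 2:** *For all $d$, $L$ and $T\ge0$,*

$$
c\,\mu_L^{3/2}\ \le\ \sigma L^{-d/2}\chi_L\ \le\ C\,\mu_L .
\tag{1.8}
$$

*The constants $c,C>0$ do not depend on $L$ or $T$. For Ising spins they are absolute.*

**Remark 1:** The upper bound is a form of the Schwartz–Soffer inequality [SS]. The lower bound is the new one. Whenever (1.6) holds, the two bounds together say

$$
0\le2\eta-\bar\eta\le\Delta,\qquad\text{equivalently}\qquad \frac d2-\Delta\le\theta\le\frac{d-\Delta}2 .
\tag{1.9}
$$

So supersymmetry requires $\Delta\le d-4$. This excludes $d=4$ and leaves $d=5$ open.

**Remark 2:** In $d=3$, where $\Delta$ is small, (1.9) explains why the much debated relation $\bar\eta=2\eta$ is nearly true. The numerical value $\bar\eta\approx1.027$ of [FM] confines $\eta$ to roughly $[0.513,\,0.521]$. The value measured there is $\eta\approx0.515$.

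The next theorem makes no reference to power laws.

**Theorem 3:** *Let $d\ge3$. There are $c,C>0$ such that for all $L$ and all $0<H\le1$,*

$$
\bar\chi_L\le C\,L^{d/2}\Big(\mathfrak m(H)+\frac1{LH}\Big)^{1/2}\chi_L+Ce^{-cL}.
\tag{1.10}
$$

*In particular, if $d=4$ and the spontaneous magnetization vanishes, then $\bar\chi_L\le o(L^2)\,\chi_L+o(1)$.*

Thus no continuous transition in $d=4$, multicritical points included, has the supersymmetric ratio $\bar\chi_L/\chi_L\asymp L^2$.

The power $3/2$ has a simple origin. Suppose that the system chooses between two states which differ at $N$ sites, so that $N$ is of the order of $|M_L|$. Their energy difference involves $N$ random fields and should be of order at most $\sigma\sqrt N$. A uniform field $H$ changes it by $HN$. Hence a field of order $\sigma/\sqrt N$ suffices to reverse the choice, and $L^d\chi_L$ should be at least of order $N^{3/2}/\sigma$. In $d=4$, supersymmetry asks for an energy of order $L^2$. This would need $N$ of order $L^4$, which is a magnetized state.

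The heuristic argument has two gaps. The $N$ sites are selected by the disorder. Also, $\chi_L$ is a derivative at $H=0$, and there is no GHS inequality to relate it to the response at $H>0$. We avoid both difficulties by never selecting a set of sites and never shifting the field. Instead we reveal the disorder gradually and follow the conditional response matrix. Convexity makes this matrix positive semidefinite. The FKG inequality bounds its norm by the square root of the conditional size of the magnetization.

Several ingredients come from earlier work. The interplay of convexity and concentration goes back to Aizenman and Wehr [AW], and Chatterjee [C] combined it with FKG to prove self-averaging. Bounding the variance of an energy difference by the number of flipped spins is central in Ding and Wirth [DW]. Following a matrix along a Brownian revealment is in the spirit of Eldan [E] and of Eldan and Gross [EG]. In physics, the breakdown of dimensional reduction has been tied to the size of avalanches [TBT].

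Chapter II proves the basic inequality for a general convex function with monotone gradient. Chapter III verifies its hypotheses for our models and bounds the tails of $M_L$. Chapter IV treats a block inside a large volume. Chapter V contains the proofs of the theorems. Two standard facts are recalled in the Appendix. Unless stated otherwise, constants may depend on $d,J,V,T,\sigma$, but never on the volume.

## II. Revealing the random fields

In this chapter $\Lambda$ is any finite set and $h=(h_x)_{x\in\Lambda}$ consists of independent centered Gaussians of variance $\sigma^2$. Let $F$ be a convex function on $\mathbb R^\Lambda$, and let $m$ be a subgradient of $F$ that grows at most linearly. We use only two further properties.

**Monotonicity:**

$$
m_x(h)\ \text{ is nondecreasing in }h_y,\text{ for all }x,y\in\Lambda .
\tag{2.1}
$$

**Uniform single-site bound:**

$$
\big\|m_x(z+sh)-\mathbb E\,m_x(z+sh)\big\|_5\le B\qquad\text{for all }x\in\Lambda,\ z\in\mathbb R^\Lambda,\ s\in[0,1].
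\tag{2.2}
$$

For $f\in\mathbb R^\Lambda$ put

$$
M=\sum_xm_x(h),\qquad X=\langle f,m(h)\rangle,\qquad\Gamma_f=\sigma^{-2}\,\mathbb E\big[X\langle f,h\rangle\big].
$$

We write $\Gamma_1$ for $\Gamma_f$ with $f\equiv1$.

**Proposition 2.1:** *Assume (2.1) and (2.2). With an absolute constant $C$,*

$$
\mathbb E|M-\mathbb EM|^{3/2}\le C\sigma\sqrt B\;\Gamma_1 .
\tag{2.3}
$$

*Moreover, for all $f$, all $K>0$ and all $p\ge2$, with $C_p$ depending only on $p$,*

$$
\operatorname{Var}X\le2\sigma\sqrt{BK}\;\Gamma_f+C_p\|X\|_4^2\Big(\frac{\|M\|_p}K\Big)^{p/2}.
\tag{2.4}
$$

**Remark:** The power $3/2$ cannot be increased. For $N$ rigidly coupled Ising spins at $T=0$ we have $M=N\operatorname{sign}\sum_xh_x$, and both sides of (2.3) are of order $N^{3/2}$.

To prepare the proof, realize $h$ as $W_1$, where $W$ is a Brownian motion in $\mathbb R^\Lambda$ with variance $\sigma^2$ per unit time. Write $\mathbb E_t$ for the expectation given the path up to time $t$. For $t<1$ put

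$$
F_t(z)=\mathbb EF(z+W_1-W_t),\qquad A_t=\nabla^2F_t(W_t).
$$

The function $F_t$ is smooth and convex. Hence $A_t$ is symmetric and positive semidefinite. Since $m=\nabla F$ almost everywhere, $\mathbb E_tm(h)=\nabla F_t(W_t)$. Itô's formula and the backward heat equation give

$$
d\,\mathbb E_tm(h)=A_t\,dW_t,\qquad \mathbb EA_t=A_0 .
\tag{2.5}
$$

Gaussian integration by parts gives

$$
\sigma^2(1-t)\,A_t=\mathbb E_t\big[(m-\mathbb E_tm)(W_1-W_t)^{\mathsf T}\big].
\tag{2.6}
$$

In particular $\langle f,A_0f\rangle=\Gamma_f$. We measure the conditional size of the magnetization by

$$
D_t=\big(\mathbb E_t|M-\mathbb EM|^{5/4}\big)^{4/5},\qquad D^*=\sup_{t<1}D_t .
$$

**Lemma 2.2:** *The operator norm of $A_t$ satisfies $\sigma^2(1-t)\|A_t\|^2\le BD_t$.*

**Proof:** Let $\Sigma_t$ be the covariance matrix of $m(h)$ under $\mathbb E_t$. For unit vectors $u,u'$, (2.6) and the Cauchy–Schwarz inequality yield

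$$
\sigma^2(1-t)\,|\langle u,A_tu'\rangle|\le\langle u,\Sigma_tu\rangle^{1/2}\,\sigma\sqrt{1-t}.
$$

Therefore $\sigma^2(1-t)\|A_t\|^2\le\|\Sigma_t\|$.

Under $\mathbb E_t$ the fields are still independent. By (2.1) and the Harris–FKG inequality, all entries of $\Sigma_t$ are nonnegative. The norm of a symmetric matrix with nonnegative entries is at most its largest row sum, so

$$
\|\Sigma_t\|\le\max_x\sum_y\Sigma_t(x,y)=\max_x\mathbb E_t\big[(m_x-\mathbb E_tm_x)(M-\mathbb EM)\big].
$$

Hölder's inequality with exponents $5$ and $5/4$, together with (2.2), bounds the last expression by $BD_t$. $\diamondsuit$

**Proof of Proposition 2.1:** By (2.5), the martingale $\mathbb E_tX$ has total quadratic variation

$$
Q=\sigma^2\int_0^1|A_tf|^2\,dt .
$$

Since $A_t$ is positive semidefinite, $|A_tf|^2\le\|A_t\|\,\langle f,A_tf\rangle$. Lemma 2.2 therefore gives the pathwise bound

$$
Q\le\sigma\sqrt{BD^*}\;Y,\qquad Y=\int_0^1\frac{\langle f,A_tf\rangle}{\sqrt{1-t}}\,dt .
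\tag{2.7}
$$

By (2.5) we have $\mathbb EY=2\Gamma_f$. Only the response at zero uniform field appears here.

The process $D_t^{5/4}$ is a martingale. Doob's inequality in $L^{4p/5}$ gives

$$
\|D^*\|_p\le C_p\|M-\mathbb EM\|_p\qquad\text{for }p>5/4 .
\tag{2.8}
$$

Take $f\equiv1$ and put $I=\mathbb E|M-\mathbb EM|^{3/2}$, which is finite. We apply the Burkholder–Davis–Gundy inequality [RY, Ch. IV], then (2.7) with Hölder's inequality, and then (2.8):

$$
I\le C\,\mathbb EQ^{3/4}\le C(\sigma\sqrt B)^{3/4}\big(\mathbb E(D^*)^{3/2}\big)^{1/4}(\mathbb EY)^{3/4}\le C'\big(\sigma\sqrt B\,\Gamma_1\big)^{3/4}I^{1/4}.
$$

This is (2.3).

For general $f$, split $\operatorname{Var}X=\mathbb EQ$ according to the size of $D^*$. By (2.7),

$$
\operatorname{Var}X\le2\sigma\sqrt{BK}\,\Gamma_f+\|Q\|_2\,\mathbb P[D^*>K]^{1/2}.
$$

The Burkholder–Davis–Gundy inequality gives $\|Q\|_2\le C\|X\|_4^2$. Markov's inequality and (2.8) bound the probability. This proves (2.4). $\diamondsuit$

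## III. Control of large fields and large magnetizations

We return to the models (1.1). For Ising spins, (2.2) holds with $B=2$. For continuous spins it follows from a comparison with a shifted configuration. Put

$$
N_x(h)=\max_y\frac{|h_y|}{1+|y-x|}.
$$

A union bound shows that all moments of $N_x(h)$ are bounded uniformly in $L$.

**Lemma 3.1:** *The map $m$ is odd and satisfies (2.1). There is $K_0$, depending only on $d,J,V$, such that for all $x,h,h'$,*

$$
|m_x(h')-m_x(h)|\le K_0\big(1+N_x(h'-h)\big).
\tag{3.1}
$$

*The same is true if the couplings on the individual bonds take arbitrary values in $[0,J]$.*

**Proof:** Oddness follows from spin-flip symmetry, and (2.1) from Lemma A.1. For Ising spins (3.1) is trivial.

For continuous spins, $V'(s)-V'(s-u)\ge gu^3-2vu$ for all $s$ and all $u\ge0$. So there is $u_0>0$ such that this difference is at least $u$ whenever $u\ge u_0$. Put

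$$
a=\max\{u_0,N_x(h'-h)\},\qquad u_y=a\,(1+2dJ+|y-x|).
$$

Neighboring values of $u$ differ by at most $a$. The function $\Psi(\phi)=\mathcal H^{h'}(\phi)-\mathcal H^h(\phi-u)$ therefore satisfies

$$
\frac{\partial\Psi}{\partial\phi_y}=\sum_{z\sim y}J_{yz}(u_y-u_z)+V'(\phi_y)-V'(\phi_y-u_y)-(h'_y-h_y)\ \ge\ -2dJa+u_y-|h_y'-h_y|\ \ge\ 0 .
$$

Lemma A.1 gives $m(h')\le m(h)+u$. Evaluating this at $x$, and then exchanging $h$ and $h'$, proves (3.1). $\diamondsuit$

Since $m(0)=0$, it follows that $m$ grows at most linearly and that $\|m_x\|_p\le C_p$. Applying (3.1) to $z$ and $z+sh$ gives (2.2), with $B$ independent of $L$ and $T$. The same $B$ works if the fields outside a set $\Lambda$ are held fixed and $F$ is regarded as a function of those inside.

To pass from the moment of order $3/2$ to the second moment, we need to know that large values of $M_L$ are rare.

**Proposition 3.2:** *Let $d\ge3$. For $0<H\le1$,*

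$$
\mathbb P\Big[\,|M_L|>L^d\Big(\mathfrak m(H)+\frac C{LH}\Big)\Big]\le2e^{-cL}.
\tag{3.2}
$$

**Proof:** Put $U=F(h+H)-F(h)$. Convexity gives $HM_L\le U$. By Lemma A.2 and the convexity of $\psi$,

$$
\mathbb EU\le L^dH\,\mathfrak m(H)+CL^{d-1}.
$$

By (3.1), each partial derivative of $U$ is at most $2K_0$ in modulus. So $U$ is Lipschitz in the Euclidean norm with constant $2K_0L^{d/2}$. Gaussian concentration [BLM] gives

$$
\mathbb P[U>\mathbb EU+L^{d-1}]\le e^{-cL^{d-2}}\le e^{-cL}.
$$

This bounds the upper tail of $M_L$. Its law is symmetric. $\diamondsuit$

## IV. A block in a large volume

In infinite volume, the magnetization of a block also feels fields that are arbitrarily far away. We condition on those fields and control their effect by the boundary influence. Write $\Lambda_r=\{x:|x|\le r\}$. Throughout this chapter we assume

$$
b_r\le Cr^{-\rho}\quad\text{for all }r\ge1,\qquad\text{with some }0<\rho<d/2 .
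\tag{4.1}
$$

**Proposition 4.1:** *Assume (4.1). For every $\kappa>0$ there is $C_\kappa$ such that, for all $1\le\ell\le R$ and $L>4R+1$,*

$$
\sum_{x,y\in\Lambda_\ell}\bar G_L(x-y)\le C\,\ell^{2d}R^{-2\rho}+C_\kappa R^{\frac{d-\rho}2+\kappa}\Big(1+\sum_{x,y\in\Lambda_\ell}G_L(x-y)\Big).
\tag{4.2}
$$

We begin with the properties of $m_x^{\pm,r}$, setting $m_x^{\pm,\infty}=m_x$. These variables depend only on the fields within distance $r$ of $x$. We have $m^{-,r}\le m^{+,r}$, and the family $m^{-,r}$ has the same law as $-m^{+,r}$. By (3.1), $\|m_x^{\pm,r}\|_p\le C_p$.

Let $r\le r'\le\infty$. By monotonicity, $m_x^{+,r'}\le m_x^{+,r}$ and $m_x^{-,r'}\ge m_x^{-,r}$, unless $|h_y|>|y-x|$ for some $y$ with $|y-x|>r$. This exceptional event has probability at most $Ce^{-cr^2}$. Consequently there are variables $e_x\ge0$ with

$$
m_x^{+,r'}\le m_x^{+,r}+e_x,\qquad m_x^{-,r'}\ge m_x^{-,r}-e_x,\qquad\|e_x\|_p\le C_pe^{-r}.
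\tag{4.3}
$$

**Lemma 4.2:** *Assume (4.1). For all $p\ge2$, $R\ge1$ and $S\subset\Lambda_R$,*

$$
\Big\|\sum_{x\in S}m_x\Big\|_p\le C_pR^{d-\rho}.
\tag{4.4}
$$

**Proof:** Let $a(r)$ be the supremum of $\|\sum_{x\in S}m_x^{+,r}\|_p$ over all tori and all sets $S$ contained in a ball of radius $r$. It is finite.

Let $k\ge2$ be an integer, and let $S$ lie in a ball of radius $kr$. Choose a maximal subset of $S$ whose points are more than $r$ apart. Assign each point of $S$ to one of these centers within distance $r$. This partitions $S$ into at most $(2k+1)^d$ sets $S_i$.

The variable $Z_i=\sum_{x\in S_i}m_x^{+,r}$ depends only on the fields within distance $2r$ of its center. Each center has at most $9^d$ centers within distance $4r$. The $Z_i$ can therefore be split into $9^d$ families of independent variables. The Marcinkiewicz–Zygmund inequality, applied to each family, gives

$$
\Big\|\sum_i(Z_i-\mathbb EZ_i)\Big\|_p\le C_p\,k^{d/2}a(r).
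$$

Also $\sum_i\mathbb EZ_i\le|S|\,b_r$. With (4.3), this bounds the positive part of $\sum_{x\in S}m_x^{+,r'}$ for every $r'\ge r$. The negative part obeys the same bound, because $m^{+,r'}\ge m^{-,r'}$ and $m^{-,r'}$ has the law of $-m^{+,r'}$. Thus

$$
\Big\|\sum_{x\in S}m_x^{+,r'}\Big\|_p\le C_p\,k^{d/2}a(r)+C_p\,k^dr^{d-\rho},
\tag{4.5}
$$

where $C_p$ does not depend on $k$.

Since $\rho<d/2$, we can fix $k$ with $C_pk^{d/2}\le\frac12k^{d-\rho}$. Taking $r'=kr$ in (4.5) and iterating gives $a(k^j)\le C_p'\,k^{j(d-\rho)}$ for all $j$. Finally, use (4.5) with $r'=\infty$ and $r=k^j$, where $k^j\le R<k^{j+1}$. $\diamondsuit$

**Proof of Proposition 4.1:** Let $X=\sum_{x\in\Lambda_\ell}m_x$. Write $\mathbb E'$ and $\operatorname{Var}'$ for expectation and variance given the fields outside $\Lambda=\Lambda_{2R}$. The left side of (4.2) equals

$$
\mathbb EX^2=\mathbb E(\mathbb E'X)^2+\mathbb E\operatorname{Var}'X .
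$$

For $x\in\Lambda_\ell$, the variables $m_x^{\pm,R}$ depend only on the fields in $\Lambda$. By (4.3) with $r=R$ and $r'=\infty$, we get $|\mathbb E'm_x|\le b_R+\mathbb E'e_x$. Hence $\|\mathbb E'X\|_2\le C\ell^dR^{-\rho}$.

For the second term we apply (2.4) conditionally, with $f=1_{\Lambda_\ell}$ and $M=\sum_{x\in\Lambda}m_x$. We then average over the outer fields, using the Cauchy–Schwarz inequality in the error term. This gives

$$
\mathbb E\operatorname{Var}'X\le2\sigma\sqrt{BK}\sum_{x,y\in\Lambda_\ell}G_L(x-y)+C_p\|X\|_4^2\Big(\frac{\|M\|_p}K\Big)^{p/2}.
$$

Take $K=R^{d-\rho+2\kappa}$. By Lemma 4.2 the last term is at most $C_pR^{2d-\kappa p}$, which is bounded once $p\ge2d/\kappa$. $\diamondsuit$

## V. Proof of the failure of dimensional reduction

**Proof of Theorem 2:** By Lemma 3.1, Proposition 2.1 applies with $\Lambda=\mathbb T_L$. We have $\mathbb EM_L=0$ and $\Gamma_1=L^d\chi_L$. So (2.3) reads

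$$
(L^d\mu_L)^{3/2}\le C\sigma\sqrt B\,L^d\chi_L,
$$

which is the lower bound in (1.8). For the upper bound, Hölder's inequality gives

$$
\sigma^2L^d\chi_L=\mathbb E\Big[M_L\sum_xh_x\Big]\le\|M_L\|_{3/2}\Big\|\sum_xh_x\Big\|_3\le C\sigma L^{3d/2}\mu_L .\qquad\diamondsuit
$$

**Proof of Theorem 3:** Let $K=L^d(\mathfrak m(H)+C/(LH))$ be the threshold in (3.2). By Theorem 2 and Proposition 3.2,

$$
\mathbb EM_L^2\le K^{1/2}\,\mathbb E|M_L|^{3/2}+\|M_L\|_4^2\,\mathbb P[|M_L|>K]^{1/2}\le CK^{1/2}L^d\chi_L+CL^{2d}e^{-cL}.
$$

Dividing by $L^d$ gives (1.10). For the last assertion take $H=L^{-1/2}$, and use that the right derivative of a convex function is right-continuous. $\diamondsuit$

The infinite volume form of the new half of (1.9) is the following.

**Proposition 5.1:** *Let $0<\Delta<d/2$ and $\eta\le2$. Suppose that*

$$
\bar G(x)\ge|x|^{-2\Delta+o(1)},\qquad G(x)\le|x|^{-(d-2+\eta)+o(1)},\qquad b_r\le r^{-\Delta+o(1)} .
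$$

*Then $\eta\le2-\frac d2+\frac32\Delta$.*

**Proof:** Fix $\kappa>0$ and choose $\rho$ with $\Delta/(1+\kappa)<\rho<\Delta$. Then (4.1) holds. Let $L\to\infty$ in (4.2), and take $R=\lceil\ell^{1+\kappa}\rceil$.

The Harris–FKG inequality gives $\bar G\ge0$, so the left side is at least $\ell^{2d-2\Delta+o(1)}$. By the choice of $\rho$, the first term on the right is of smaller order. The sum of $G$ over $\Lambda_\ell\times\Lambda_\ell$ is at most $\ell^{d+2-\eta+o(1)}$. Comparing exponents,

$$
2d-2\Delta\le(1+\kappa)\Big(\frac{d-\rho}2+\kappa\Big)+d+2-\eta .
$$

Letting $\kappa\downarrow0$ proves the claim. $\diamondsuit$

**Proof of Theorem 1:** In case (i) we have $\mu_L\ge L^{-1/8+o(1)}$. Theorem 2 then gives $\chi_L\ge L^{29/16+o(1)}$, whereas $7/4=28/16$.

In case (ii), take $H=L^{-15/16}$ in (1.10). The bracket is at most $L^{-1/16+o(1)}$. Hence $\bar\chi_L\le L^{15/4-1/32+o(1)}$, contrary to the assumption.

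In case (iii), Proposition 5.1 applies with $\Delta=1/8$ and $\eta=1/4$. It gives $1/4\le3/16$, which is false. $\diamondsuit$

Finally we show that the conclusion is not special to Gaussian fields. For other laws we use the response to a small nonzero field, $\mathfrak m_L(H)=L^{-d}\,\mathbb EM_L(h+H)$, in place of $\chi_L$.

**Proposition 5.2:** *Let the $h_x$ be i.i.d. and symmetric. Assume that either (a) their law has a density and satisfies a Poincaré inequality, or (b) they are bounded, the spins are Ising, and $T>0$. Then for $0<H\le1$,*

$$
L^{-d}\,\mathbb E|M_L|\le2\,\mathfrak m_L(H)+\frac{C\sqrt{\mathfrak m_L(H)}}{HL^{d/2}} .
\tag{5.1}
$$

*In particular, in $d=4$ the bounds $L^{-4}\mathbb E|M_L|\ge L^{-1/8+o(1)}$ and $\sup_{0<H\le1}H^{-1/15}\mathfrak m_L(H)\le L^{o(1)}$ cannot hold together.*

**Proof:** Put $U=F(h+H)-F(h)$. Its partial derivatives are $w_x=m_x(h+H)-m_x(h)$. By Lemma 3.1, $0\le w_x\le2K_0$. Therefore

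$$
\sum_x\mathbb Ew_x^2\le2K_0\sum_x\mathbb Ew_x=2K_0L^d\,\mathfrak m_L(H).
$$

We claim that $\operatorname{Var}U\le C\sum_x\mathbb Ew_x^2$. In case (a) this is the tensorized Poincaré inequality [BLM].

In case (b), let $|h_x|\le a$. We can write

$$
w_x=\tanh\frac{h_x+\xi'}T-\tanh\frac{h_x+\xi}T,
$$

where $\xi\le\xi'$ do not depend on $h_x$. A shift of the argument by $s$ changes $\cosh^{-2}$ by a factor of at most $e^{2|s|}$. So varying $h_x$ within $[-a,a]$ changes $w_x$ by a factor of at most $e^{4a/T}$. Resampling $h_x$ thus changes $U$ by at most $2ae^{4a/T}w_x$, and the claim follows from the Efron–Stein inequality [BLM].

Convexity gives $HM_L(h)\le U\le HM_L(h+H)$, so $0\le\mathbb EU\le HL^d\mathfrak m_L(H)$. Since the law of $M_L$ is symmetric,

$$
\tfrac12H\,\mathbb E|M_L|\le\mathbb E\max(U,0)\le\mathbb EU+\sqrt{\operatorname{Var}U}.
$$

This proves (5.1). For the last assertion take $H=L^{-60/31}$. Both terms in (5.1) are then at most $L^{-4/31+o(1)}$, and $4/31>1/8$. $\diamondsuit$

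## Appendix

We recall two standard facts in the form in which they were used. Call a Hamiltonian *ferromagnetic* if

$$
\mathcal H(\phi\wedge\phi')+\mathcal H(\phi\vee\phi')\le\mathcal H(\phi)+\mathcal H(\phi').
$$

This holds for (1.1) with any nonnegative couplings. For continuous spins it is preserved by the shifts $\phi\mapsto\phi-u$.

**Lemma A.1:** *Let $\mathcal H_1,\mathcal H_2$ be Hamiltonians of this form, with $\mathcal H_2-\mathcal H_1$ nondecreasing in every spin. Then their local magnetizations satisfy $m^{(2)}\le m^{(1)}$, at every $T\ge0$.*

**Proof:** For $T>0$, the second Gibbs measure has a nonincreasing density with respect to the first. The claim is then the FKG inequality [P].

For $T=0$, let $\phi^i$ minimize $\mathcal H_i$. Then

$$
0\le\mathcal H_2(\phi^1\wedge\phi^2)-\mathcal H_2(\phi^2)\le\mathcal H_1(\phi^1\wedge\phi^2)-\mathcal H_1(\phi^2)\le\mathcal H_1(\phi^1)-\mathcal H_1(\phi^1\vee\phi^2)\le0 .
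$$

So $\phi^1\wedge\phi^2$ minimizes $\mathcal H_2$, and $\phi^1\vee\phi^2$ minimizes $\mathcal H_1$. With $\mathcal H_1=\mathcal H_2$, this shows that the compact set of minimizers has a largest and a smallest element. In general it shows that both of these elements are ordered as claimed. $\diamondsuit$

**Lemma A.2:** *Put $\psi_L(H)=L^{-d}\,\mathbb EF(h+H)$. The limit $\psi(H)$ exists, and $|\psi_L(H)-\psi(H)|\le C/L$ uniformly in $|H|\le1$.*

**Proof:** For arbitrary couplings in $[0,J]$, Lemma 3.1 and integration by parts give

$$
\mathbb E\langle\phi_x^2\rangle=\mathbb Em_x^2+T\sigma^{-2}\,\mathbb E[h_xm_x]\le C,
$$

where $m_x$ is evaluated at $h+H$. The derivative of $F$ with respect to the coupling on the bond $\{x,y\}$ is $-\frac12\langle(\phi_x-\phi_y)^2\rangle$. So switching off one bond changes $\mathbb EF$ by at most $C$.

The torus of side $kL$, and a union of $k^d$ tori of side $L$, both become $k^d$ disjoint cubes after $O(k^dL^{d-1})$ bonds are switched off. Hence $|\psi_{kL}-\psi_L|\le C/L$. Comparing $\psi_L$ and $\psi_{L'}$ with $\psi_{LL'}$ gives $|\psi_L-\psi_{L'}|\le C/L+C/L'$, and the lemma follows. $\diamondsuit$
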